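\documentclass[twoside]{amsart}

\usepackage{latexsym,amssymb}

\def\demo{\noindent{\bf Proof. }}
\def\QED{\hfill$\square$}
\def\step#1{\smallskip\noindent{\it #1}}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\AF}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\baselineskip=16pt

\title[Affine space curves are set-theoretic complete intersections]
{{\Large\bf Affine space curves are \\ set-theoretic complete intersections}}
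\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification}. Primary 14M10;
Secondary 13C40, 13H05, 14H50.}

\begin{abstract}
We prove that, over an algebraically closed field, every curve in affine
three-space is the set-theoretic intersection of two surfaces. This is deduced
from the corresponding statement for ideals of height two in excellent regular
local rings of dimension three with algebraically closed residue field.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this note is a paper of A. Corso and C. Polini \cite{CP},
which builds on a cancellation theorem of C. Huneke \cite{H}. In their
applications, both articles compare an ideal $I$ with a subideal that has few
generators and the same radical, and they use residual intersections to decide
which powers of $I$ lie in the subideal. The standard subideals of this kind are
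the {\it reductions} of $I$, that is, the ideals $J \subset I$ with
$I^{r+1}=JI^r$ for some $r$. The first case of interest is a radical ideal $I$
of height two in a three-dimensional regular local ring with infinite residue
field. There a minimal reduction $J$ has at most three generators, and
cancellation gives $I^2 \subset J$ $($see \cite[Corollary~3.3]{CP}$)$.

Behind such results lies a much older question: can the third generator be
dispensed with? An ideal of height $g$ is called a {\it set-theoretic complete
intersection} if it has the same radical as an ideal generated by $g$ elements.
Reductions cannot decide this property, because a radical ideal of height $g$ in
a regular local ring has a reduction with $g$ generators only if it is itself a
complete intersection \cite{CN1}. The classical problem asks whether every curve
in $\AF^3$, or even every germ of such a curve, is a set-theoretic complete
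intersection; we refer to \cite{L} for its history. Here and below a {\it curve}
is a reduced closed subscheme of pure dimension one, possibly reducible.

D. Ferrand and L. Szpiro gave a positive answer for local complete intersection
curves \cite{F, S}, and N. Mohan Kumar extended their theorem to $\AF^n$
\cite{MK}. Using the Frobenius map, R.C. Cowsik and M.V. Nori settled all affine
curves in positive characteristic \cite{CN2}. In characteristic zero the answer
is positive for special classes, such as monomial space curves \cite{B}. In the
local case it is also positive when the symbolic Rees algebra is Noetherian
\cite{C}, but this condition can fail \cite{R}. To our knowledge the general
case has remained open, even for prime ideals of ${\mathbb C}[[x,y,z]]$; the
question is raised again for an explicit family of primes in \cite{GP}.

We solve the problem over algebraically closed fields. Theorem~\ref{local} says
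that {\it every ideal of height two in a three-dimensional excellent regular
local ring with algebraically closed residue field is a set-theoretic complete
intersection}. The ring may have any characteristic, equal or mixed.
Corollary~\ref{affine} says that {\it every curve in $\AF^3$ over an
algebraically closed field is the set of common zeros of two polynomials}. No
assumption is made on the singularities.

The local theorem is proved by blowing up the maximal ideal and using induction.
The difficulty is to bring local equations of the strict transform back down.
This is done by Theorem~\ref{plane}: a finite flat local complete intersection
$W$ in the projective plane over a complete regular local ring is cut out, as a
set, by two forms. To prove it we look for a plane curve through $W$ on which a
multiple of $W$ is linearly equivalent to a multiple of the line section. We
begin with any suitable curve through $W$, add many lines, and smooth the new
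nodes at different speeds. The positions of the lines control the Picard group
of the original curve, and the smoothing parameters control the rest.

Several ingredients of this argument are borrowed. The independent smoothing of
the nodes of a plane curve goes back to Severi. Attaching many rational curves
in order to remove obstructions is a device familiar from \cite{GHS}. Twisting a
line bundle by components of a special fiber comes from the theory of limit
linear series \cite{EH}, and the way the twist depends on the smoothing is used
in \cite{EM}. Finally, as in \cite{CN2}, we pass from local to global equations
by putting a local complete intersection structure on the curve and applying the
theorem of Ferrand and Szpiro.

\medskip

\section{The main results}

Throughout, $k$ is an algebraically closed field of arbitrary characteristic and
$\lambda$ denotes length. We write $V(F,\ldots)$ for the subscheme defined by
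forms $F,\ldots$, and in a local ring of projective space we identify a form
with a dehomogenization of it.

\subsection{The plane case}

Let $Y \subset \PP^2_k$ be an integral curve. Its Picard scheme ${\rm Pic}(Y)$
is smooth with tangent space $H^1(\OO_Y)$, and the line bundles of any fixed
degree form an irreducible component $($see \cite[8.4 and 9.2]{BLR}$)$. On the
smooth locus of $Y$, the differential of $q \mapsto \OO_Y(q)$ is, up to sign,
the connecting map $H^0(\OO_Y(q)|_q) \rightarrow H^1(\OO_Y)$. We need the
following form of Jacobi inversion.

\begin{Lemma}\label{jacobi}
Let $Y \subset \PP^2_k$ be an integral curve of arithmetic genus
$\gamma \geq 1$, and let $U$ be a nonempty open set of smooth points of $Y$. Let
$n_1, \ldots, n_N$ be integers, at least $3\gamma$ of which are nonzero in $k$,
and consider
\[
\alpha \colon U^N \longrightarrow {\rm Pic}(Y), \qquad
(q_1, \ldots, q_N) \longmapsto \OO_Y(n_1q_1 + \cdots + n_Nq_N).
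\]
Then every line bundle ${\mathcal M}$ of degree $\sum n_j$ is the image of a
point with pairwise distinct coordinates at which $d\alpha$ is surjective.
\end{Lemma}
\demo
Since $Y$ is integral and $h^0(\omega_Y)=\gamma$, no nonzero section of
$\omega_Y$ vanishes at $\gamma$ general points $q_1, \ldots, q_{\gamma}$. By
duality $H^1(\OO_Y(q_1+ \cdots +q_{\gamma}))=0$, so the images of the
corresponding $\gamma$ connecting maps span $H^1(\OO_Y)$.

Choose three disjoint blocks of $\gamma$ indices $j$ with $n_j \not= 0$ in $k$.
By the above, the partial sum $\alpha_i \colon U^{\gamma} \rightarrow
{\rm Pic}(Y)$ over the $i$th block is \'etale on a dense open set $V_i$. Put
$V = V_1 \times V_2 \times V_3 \times U^{N-3\gamma}$ and
$Z = V \cap \alpha^{-1}({\mathcal M})$. Each $\alpha_i(V_i)$ is a dense open
subset of a component of ${\rm Pic}(Y)$. Hence
$\alpha_1(V_1)+\alpha_2(V_2)$ is a whole component, and $Z$ is not empty.

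Two indices $i \not= j$ miss one of the blocks, so the map
$(\alpha, q_i, q_j) \colon V \rightarrow {\rm Pic}(Y) \times U^2$ is smooth.
Therefore $(q_i,q_j) \colon Z \rightarrow U^2$ is open, and the locus $q_i=q_j$
is nowhere dense in $Z$. Any point of $Z$ outside these finitely many loci has
the required properties. \QED

\medskip

Let $(A, \n)$ be a complete regular local ring with residue field $k$, and let
$p$ be a closed point of $\PP^2_A$. The completed local ring $\widehat{\OO}_p$
is a power series ring over $A$ in two affine coordinates. Suppose that
$a, b \in \widehat{\OO}_p$ form a system of parameters modulo $\n$. Then
$\widehat{\OO}_p/(a,b)$ is a finite free $A$-module, and by Nakayama's lemma it
is generated as an algebra by the two coordinates. Its spectrum is therefore a
closed subscheme $W(a,b)$ of $\PP^2_A$, finite and flat over $A$, whose only
closed point is $p$ and whose ideal in $\widehat{\OO}_p$ is $(a,b)$.

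\begin{Theorem}\label{plane}
Let $(A,\n)$ be a complete regular local ring with residue field $k$, and let
$\Sigma$ be a nonempty finite set of closed points of $\PP^2_A$. For
$p \in \Sigma$ let $a_p, b_p \in \widehat{\OO}_p$ form a system of parameters
modulo $\n$, and let $W$ be the disjoint union of the schemes $W(a_p,b_p)$. Then
there exist forms $F, G \in A[X_0,X_1,X_2]$ of positive degrees and an integer
$l \geq 1$ such that
\begin{itemize}
\item[$(${\it a}$)$]
$V(F,G)$ and $W$ have the same support;

\item[$(${\it b}$)$]
$(F,b_p)=(a_p,b_p)$ and $(F,G)=(F,b_p^{\,l})$ in $\widehat{\OO}_p$ for every
$p \in \Sigma$.
\end{itemize}
\end{Theorem}
\demo
A bar denotes reduction modulo $\n$. Let $\II$ be the ideal sheaf of $W$. By
flatness $\overline{\II}=\II/\n\II$ is the ideal sheaf of $\overline{W}$. Let
$\nu$ be the length of $\overline{W}$.

\step{Step 1: A first curve through $W$.}
Fix $d \geq 3$ so large that $\overline{\II}(d-1)$ is globally generated and
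$H^1(\overline{\II}(n))=0$ for all $n \geq d$. For such $n$ the forms of degree
$n$ over $A$ map onto the free module $H^0(\OO_W(n))$. Hence every section of
$\overline{\II}(n)$ lifts to a section of $\II(n)$.

The sections of $\overline{\II}(d)$ generate this sheaf and embed
$\PP^2_k \setminus \Sigma$. Thus a general one generates
$(\overline{a}_p, \overline{b}_p)/(\overline{b}_p)$ for every $p \in \Sigma$
and, by Bertini's theorems, defines an integral curve $C_0$. Lift it to
$F_0 \in H^0(\II(d))$. By Nakayama's lemma
\begin{equation}\label{first}
(F_0, b_p) = (a_p,b_p) \quad \mbox{for every } p \in \Sigma.
\end{equation}
In particular $\overline{W}$ is a Cartier divisor of degree $\nu$ on $C_0$. Let
$\gamma$ be the arithmetic genus of $C_0$.

\step{Step 2: Adding lines.}
Choose $N \geq 6\gamma$ with $N \equiv d \pmod 2$, and a multiple $M$ of $2\nu$
with $M > N+d$. Set
\[
l = \frac{M(d+N)}{\nu}, \qquad n_j = M+N+1-d-2j \quad (1 \leq j \leq N).
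\]
The $n_j$ are consecutive positive odd integers. No prime divides two neighbors,
so at least $3\gamma$ of them are nonzero in $k$. Moreover
$\sum n_j = N(M-d) = l\nu-(M+N)d$.

The lines that meet $C_0$ in $d$ distinct points form a dense open subset of the
dual plane, so all but finitely many points of $C_0$ lie on such a line. Let
$U \subset C_0 \setminus \Sigma$ be a nonempty open set of smooth points with
this property. Lemma~\ref{jacobi} gives distinct points $q_1, \ldots, q_N \in U$
such that
\begin{equation}\label{class}
\OO_{C_0}\Big(l\,\overline{W} - \sum_j n_jq_j\Big)(-M-N) \simeq \OO_{C_0}
\end{equation}
and $d\alpha$ is surjective at $(q_1, \ldots, q_N)$.

For $j=1, \ldots, N$ in turn, let $C_j$ be a general line through $q_j$, and let
$L_j$ be a linear form over $A$ lifting its equation. The curve
$C = C_0 \cup C_1 \cup \ldots \cup C_N$ has degree $D=d+N$. The lines avoid
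$\Sigma$, no three components of $C$ have a common point, and any two meet
transversally at smooth points. Let $E$ be the set of points lying on two
components; we call them the {\it nodes}. Put
$E' = E \setminus \{q_1, \ldots, q_N\}$. We may assume that $X_0$ vanishes at no
node, and at the nodes we dehomogenize with respect to $X_0$.

Let $\pi = \prod_j (n_j+1)$. To a node $e \in C_i \cap C_j$ with $i<j$ we attach
the positive integers
\[
s_e = \left\{ \begin{array}{ll} n_j+1 & \mbox{if } e = q_j \\
1 & \mbox{if } e \in E' \end{array} \right.
\qquad \mbox{and} \qquad w_e = \frac{(j-i)\pi}{s_e}.
\]

\step{Step 3: Smoothing the nodes.}
For each node $e$ there is a form $\Phi_e \in H^0(\II(D))$ whose reduction takes
the value $1$ at $e$ and $0$ at the other nodes. By Step~1 it suffices to find
the reduction, up to a scalar. If $e \in C_i \cap C_j$ with $1 \leq i<j$, take
$X_0^2\,\overline{F}_0 \prod_{r \not= i,j} \overline{L}_r$. If
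$e \in C_0 \cap C_j$, take $\Psi \prod_{r \not= j} \overline{L}_r$, where
$\Psi \in H^0(\overline{\II}(d+1))$ is nonzero at $e$ and vanishes at the other
$d-1$ points of $C_0 \cap C_j$. Such a $\Psi$ exists, since
$H^1(\overline{\II}(d))=0$ makes
$H^0(\overline{\II}(d+1)) \rightarrow H^0(\OO_{C_j}(d+1))$ surjective.

Introduce variables $\sigma_1, \ldots, \sigma_N$ and $\tau_e$ for $e \in E$. Over
$\Lambda_0 = A[[\sigma, \tau]]$ consider the forms
\[
P_0 = F_0, \qquad P_j = L_j+\sigma_jX_0 \quad (j \geq 1), \qquad
Q_j = \prod_{i \not= j} P_i \quad (j \geq 0),
\]
\[
{\bf F} = P_0P_1 \cdots P_N + \sum_{e \in E} \tau_e \Phi_e .
\]
The scheme $V({\bf F})$ is flat over $\Lambda_0$ with closed fiber $C$. At
$p \in \Sigma$ the form $Q_0$ is a unit and each $\Phi_e$ lies in $(a_p,b_p)$.
So $($\ref{first}$)$ and Nakayama's lemma give
\begin{equation}\label{cartier}
({\bf F}, b_p) = (a_p,b_p)
\end{equation}
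in the completed local ring of $\PP^2_{\Lambda_0}$ at $p$. Hence the base change
of $W$ is a relative effective Cartier divisor on $V({\bf F})$. We denote it,
and its further base changes, again by $W$.

Let $e \in C_i \cap C_j$ be a node, with $i<j$. The completed local ring of
$\PP^2_{\Lambda_0}$ at $e$ is the power series ring over $\Lambda_0$ in $Q_i$ and
$P_i$. We claim that it has coordinates $u,v$ such that
\begin{equation}\label{node}
{\bf F} = uv - t_e, \qquad u \equiv Q_i, \quad v \equiv P_i \pmod{(\tau)},
\end{equation}
where $t_e \in (\tau)\Lambda_0$ is congruent to $-\tau_e$ modulo
$\m_{\Lambda_0}(\tau)$. Indeed, start with $u=Q_i$, $v=P_i$ and $t_e=0$. If
${\bf F} = uv-t_e+\varphi$ with $\varphi \in (\tau)^n$, write
$\varphi = c+u\varphi_1+v\varphi_2$ with $c \in \Lambda_0$ and
$c, \varphi_1, \varphi_2 \in (\tau)^n$. Replacing $u,v,t_e$ by
$u+\varphi_2$, $v+\varphi_1$, $t_e-c$ changes the error to
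$-\varphi_1\varphi_2 \in (\tau)^{2n}$. The process converges, and the congruence
for $t_e$ is read off from its first step.

It follows that the $t_e$ generate the ideal $(\tau)$ and that $\Lambda_0$ is
the power series ring over $A$ in the $\sigma_j$ and the $t_e$. Let $t$ and
$\eta_e$, for $e \in E'$, be new variables. Let $c_e$, for $e \in E'$, be units
of $A$, to be chosen in Step~5. Put $\Lambda = A[[t, \sigma, \eta]]$ and define a
local homomorphism of $A[[\sigma]]$-algebras $\Lambda_0 \rightarrow \Lambda$ by
\[
t_e \longmapsto \kappa_e\, t^{w_e}, \qquad
\kappa_e = \left\{ \begin{array}{ll} c_e(1+\eta_e) & \mbox{if } e \in E' \\
1 & \mbox{otherwise.} \end{array} \right.
\]
Let $\CC \subset \PP^2_{\Lambda}$ be the base change of $V({\bf F})$. As
$(\tau)$ maps into $(t)$, the subscheme $t=0$ of $\CC$ is defined by
$P_0 \cdots P_N$. It is the union of the curves $\YY_j = V(P_j)$ over
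$\Lambda/(t)$. Each node $e \in C_i \cap C_j$ extends to a section ${\bf e}$ of
$\YY_i \cap \YY_j$ over $\Lambda/(t)$.

\step{Step 4: Twisting.}
Consider the coherent ideal sheaf
\[
\NN = \bigcap_{j=0}^N \big( t^{j\pi}\OO_{\CC} : Q_j^{\infty} \big)
\subset \OO_{\CC}.
\]
It equals $\OO_{\CC}$ where $t$ is a unit. We show that it is invertible, which
can be checked at the points of $C$. Note that $P_jQ_j \in (t)$ on $\CC$.

On the open set where $Q_j$ is a unit we have $P_j \in (t)$, hence $Q_r \in (t)$
for $r \not= j$. So there $\NN$ is generated by the non zerodivisor $t^{j\pi}$.
These open sets cover $C \setminus E$.

Now let $e \in C_i \cap C_j$ with $i<j$, and drop the index $e$. By
$($\ref{node}$)$ the completed local ring of $\CC$ at $e$ is the Cohen--Macaulay
ring $O = \Lambda[[u,v]]/(uv-\kappa t^w)$. Modulo $t$, the elements $Q_i$ and
$Q_j$ are unit multiples of $u$ and $v$ respectively, and the other $Q_r$
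vanish. Thus
\[
\NN O = (t^{i\pi}O : u^{\infty}) \cap (t^{j\pi}O : v^{\infty}).
\]
The element $z = t^{i\pi}u^s$ satisfies $v^sz = \kappa^s t^{j\pi}$. So $z$ is a
non zerodivisor in $\NN O$, and it generates this ideal once $u$ or $v$ is
inverted. The ideal $(u,v)$ has height two, so it lies in no associated prime of
$zO$. Hence $\NN O = zO$, as required.

The same computation describes $\NN$ modulo $t$. The local generator $t^{j\pi}$
restricts to a rational section $\rho_j$ of $\NN|_{\YY_j}$, which is a generator
away from the sections ${\bf e}$. At a node as above one has
\begin{equation}\label{glue}
z|_{\YY_i} = u^s \rho_i, \qquad z|_{\YY_j} = \kappa^s v^{-s} \rho_j .
\end{equation}
Here $u=Q_i$ is a local equation of ${\bf e}$ on $\YY_i$, and $v=P_i$ is one on
$\YY_j$. Therefore $\rho_j$ identifies $\NN|_{\YY_j}$ with
$\OO_{\YY_j}(\Delta_j)$, where
\[
\Delta_j = \sum_{i<j} \ \sum_{e \in C_i \cap C_j} s_e\,{\bf e}
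\ - \ \sum_{i>j} \ \sum_{e \in C_i \cap C_j} s_e\,{\bf e},
\]
and $($\ref{glue}$)$ says how these line bundles are glued. We stress that
modulo $t$ the quantities $c_e$ and $\eta_e$ occur only in the factor $\kappa^s$
of $($\ref{glue}$)$.

Define the line bundle
\[
\LL = \OO_{\CC}(lW)(-M) \otimes \NN .
\]
For $j \geq 1$ its degree on the line $C_j$ is
\[
-M + (d+n_j) + (j-1) - (N-j) = 0 .
\]
On $\YY_0$ we have $\Delta_0 = -\sum_{j \geq 1} \big( (\YY_0 \cap \YY_j) +
n_j{\bf q}_j \big)$, and each $\YY_0 \cap \YY_j$ is cut out by a linear form.
Hence
\begin{equation}\label{restrict}
\LL|_{\YY_0} \simeq \OO_{\YY_0}\Big(lW - \sum_j n_j{\bf q}_j\Big)(-M-N).
\end{equation}
In view of $($\ref{class}$)$, the restriction of $\LL$ to every component of $C$
is trivial.

\step{Step 5: Making $\LL$ trivial over $A[[t]]$.}
By Step~4 each $\LL|_{C_j}$ is identified with a line bundle that does not depend
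on the $c_e$. Choose a nowhere vanishing section $\theta_j$ of it. For
$j \geq 1$ rescale $\theta_j$ so that it matches $\theta_0$ at $q_j$. At a node
$e \in E'$ we have $s_e=1$, so by $($\ref{glue}$)$ we can choose $c_e$ to make
the two sections match at $e$. With these choices the $\theta_j$ glue to a
nowhere vanishing section $\theta$ of $\LL|_C$. We use it to identify $\LL|_C$
with $\OO_C$.

There is a finite complex of finite free $\Lambda$-modules that computes the
cohomology of $\LL$ after every base change $($see \cite[Section~5]{M}$)$, and we
may take it to be minimal. Since $h^0(\OO_C)=1$, it has the form
\begin{equation}\label{complex}
0 \longrightarrow \Lambda \xrightarrow{\ (h_1, \ldots, h_{\mu})\ }
\Lambda^{\mu} \longrightarrow 0, \qquad \mu = h^1(\OO_C), \quad
h_i \in \m_{\Lambda}.
\end{equation}
We claim that the Jacobian matrix of $h_1, \ldots, h_{\mu}$ with respect to the
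variables $\sigma, \eta$ has rank $\mu$ at the closed point.

Let $\xi$ be one of these variables. Map $\Lambda$ onto the dual numbers
$k[\varepsilon]$ by sending $\xi$ to $\varepsilon$ and killing $\n$, $t$ and the
other variables. The pullback $\LL_{\xi}$ of $\LL$ fits into an exact sequence
\[
0 \rightarrow \OO_C \longrightarrow \LL_{\xi} \longrightarrow \OO_C
\rightarrow 0 .
\]
Let $o(\xi) \in H^1(\OO_C)$ be the image of $\theta$ under the connecting map.
Computed with $($\ref{complex}$)$, this vector is the column of the Jacobian
matrix belonging to $\xi$. So we must show that the $o(\xi)$ span $H^1(\OO_C)$.
The sequence $0 \rightarrow \OO_C \rightarrow \bigoplus_j \OO_{C_j} \rightarrow
\bigoplus_{e \in E} k \rightarrow 0$ yields the exact sequence
\[
k^{N+1} \longrightarrow k^E \stackrel{\partial}{\longrightarrow} H^1(\OO_C)
\longrightarrow H^1(\OO_{C_0}) \rightarrow 0 .
\]
The constant functions on the lines can be used to clear the coordinates at
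$q_1, \ldots, q_N$ of any vector in $k^E$. Hence the image of $\partial$ is
spanned by the images $\partial(1_e)$ of the basis vectors with $e \in E'$.

If $\xi=\eta_e$, the curve over $k[\varepsilon]$ is constant. The constant
extensions of the $\theta_j$ match at every node except $e$, where by
$($\ref{glue}$)$ they differ by the factor $1+\varepsilon$. Thus
$o(\eta_e) = \pm \partial(1_e)$, and these vectors span the image of $\partial$.

If $\xi=\sigma_j$, the curve over $k[\varepsilon]$ contains the constant curve
$C_0 \otimes_k k[\varepsilon]$. The image of $o(\sigma_j)$ in $H^1(\OO_{C_0})$ is
then the class of the restriction of $\LL_{\xi}$ to that curve. The points
${\bf q}_i$ with $i \not= j$ stay fixed, while ${\bf q}_j$ moves along $C_0$ with
nonzero velocity because $X_0(q_j) \not= 0$. By $($\ref{restrict}$)$, this class
is a nonzero multiple of the $j$th partial derivative of $\alpha$. As $d\alpha$
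is surjective, these classes span $H^1(\OO_{C_0})$. This proves the claim.

By the claim, $h_1, \ldots, h_{\mu}$ are part of a system of variables of the
power series ring $\Lambda$ over $A[[t]]$. So there is a local homomorphism of
$A[[t]]$-algebras $\Lambda \rightarrow A[[t]]$ that kills every $h_i$. After this
base change $($\ref{complex}$)$ has zero differential, and hence $\theta$ extends
to a global section of $\LL$. The zero locus of the extension is proper over
$A[[t]]$ and misses the closed fiber, so it is empty.

\step{Step 6: Removing the variable $t$.}
Let $B = A[[t]][t^{-1}]$, and let $F$ be the image of ${\bf F}$ in
$B[X_0,X_1,X_2]$. Over $B$ the sheaves $\LL$ and $\NN$ are both trivial, so
$\OO(lW) \simeq \OO(M)$ on $V(F)$. The canonical section of $\OO(lW)$ thus gives
a section of $\OO_{V(F)}(M)$. Since $H^1(\PP^2_B, \OO(M-D))=0$, it lifts to a
form $G$ of degree $M$. Let $W'$ be the union of the schemes $W(a_p^2,b_p)$, and
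let $W''$ be the scheme defined by $\II^l$. By $($\ref{cartier}$)$ and the choice
of $G$, we have equalities of closed subschemes of $\PP^2_B$,
\begin{equation}\label{spread}
V(F) \cap W'_B = W_B, \qquad V(F,G) = V(F) \cap W''_B .
\end{equation}

The map $A \rightarrow B$ is regular, because $A[[t]]$ is the completion of the
excellent ring $A[t]_{(\n,t)}$. By Popescu's theorem \cite{P}, every regular map
of Noetherian rings is a filtered colimit of smooth maps. The forms $F, G$ and
the equalities $($\ref{spread}$)$ involve finitely many elements and relations,
so they descend to a smooth $A$-algebra $B'$ that maps to $B$. We have
$B'/\n B' \not= 0$, since this ring maps to $B/\n B = k((t))$. As $k$ is
algebraically closed there is an $A$-algebra map $B' \rightarrow k$, and as $B'$
is smooth and $A$ is complete it lifts to $B' \rightarrow A$.

Specializing along this map, we obtain forms $F,G$ over $A$ that satisfy
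$($\ref{spread}$)$ with $A$ in place of $B$. The first equality gives
$W \subset V(F)$ and, by Nakayama's lemma, $(F,b_p)=(a_p,b_p)$. The second one
then gives $(${\it a}$)$ and $(F,G)=(F,b_p^{\,l})$. \QED

\subsection{The local case}

For the global applications we keep track of the scheme structure that two
equations put on a curve.

\begin{Definition}
{\rm Let $(R,\m)$ be a regular local ring of dimension three, let $I$ be a
radical ideal of height two, and let $l \geq 1$. Two elements $f,g$ form an
{\it $l$-pair} for $I$ if
\begin{enumerate}
\item
$\sqrt{(f,g)}=I$;

\item
for every minimal prime $\p$ of $I$, the ring $R_{\p}/(f)$ is a discrete
valuation ring in which $g$ has value $l$.
\end{enumerate} }
\end{Definition}

If $f,g$ is an $l$-pair, then $f,g^n$ is an $nl$-pair. Moreover, since $(f,g)$ is
unmixed,
\begin{equation}\label{sat}
(f,g) = \big( (f)+I^l \big) : \m^{\infty}.
\end{equation}
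The next lemma shows that the first member of a pair may be perturbed.

\begin{Lemma}\label{perturb}
Let $f,g$ be an $l$-pair for $I$, with $l \geq 2$. Then there is an integer $n$
such that every $f' \in f+\m^nI$ is the first member of an $l$-pair for $I$.
\end{Lemma}
\demo
Pick $x \in \m$ outside the minimal primes of $I$. By $($\ref{sat}$)$ there are
$c \geq 0$ and $r \in R$ with $x^cg-rf \in I^l$. Choose $m \geq l$ with
$I^m \subset \m (f,g)$, and $n$ with $\m^n \subset (x^{c+1})+I^m$. Any
$f' \in f+\m^nI$ can be written as $f' = f+x^{c+1}h+h'$ with $h \in I$ and
$h' \in I^m$. Set $g' = g+xrh \in I$. Then
\[
x^cg'-rf' \in I^l \qquad \mbox{and} \qquad (f',g',x) = (f+h',g,x) = (f,g,x).
\]
In particular $f',g',x$ is a regular sequence. The associativity formula for
multiplicities, applied to both sequences, gives
\[
\sum_{\q} \lambda\big(R_{\q}/(f',g')\big)\, \lambda\big(R/(\q,x)\big)
= \lambda\big(R/(f,g,x)\big) = \sum_{\p} l \, \lambda\big(R/(\p,x)\big).
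\]
Here $\q$ runs over the minimal primes of $(f',g')$ and $\p$ over those of $I$.
Every $\p$ occurs among the $\q$, and
\[
\lambda\big(R_{\p}/(f',g')\big) \geq \lambda\big(R_{\p}/((f')+\p^l)\big) \geq l
\]
because $R_{\p}/(f')$ has dimension one. Hence there are no other primes $\q$,
and these inequalities are equalities. As $l \geq 2$, the last equality forces
$R_{\p}/(f')$ to have embedding dimension one. So $f',g'$ is an $l$-pair. \QED

\medskip

We now come to the main local result.

\begin{Theorem}\label{local}
Let $R$ be an excellent regular local ring of dimension three with algebraically
closed residue field. Then every radical $R$-ideal $I$ of height two has an
$l$-pair for some $l$. In particular, every $R$-ideal of height two is a
set-theoretic complete intersection.
\end{Theorem}
\demo
Assume first that $R$ is complete. We use induction on the colength
$\delta(R/I)$ of $R/I$ in its normalization, which is finite. If
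$\delta(R/I)=0$, then $R/I$ is regular and two generators of $I$ form a
$1$-pair.

Let $\delta(R/I)>0$ and write $\m=(x_0,x_1,x_2)$. These generators embed the
blowup $X$ of $\m$ in $\PP^2_R$, and the two schemes have the same closed fiber
$\PP^2_k$. The strict transform $\Gamma' \subset X$ of ${\rm Spec}(R/I)$ is the
blowup of the maximal ideal of $R/I$. Thus $\Gamma'={\rm Spec}(S)$ for a finite
birational extension $S$ of $R/I$, and $S \not= R/I$ since $\m/I$ is not
principal. Let $\Sigma$ be the set of closed points of $\Gamma'$. Then $S$ is the
product of the complete reduced one-dimensional local rings $S_p$, for
$p \in \Sigma$, and $\delta(S_p) < \delta(R/I)$.

For $p \in \Sigma$ the ring $T_p=\widehat{\OO}_{X,p}$ is a complete regular local
ring of dimension three with residue field $k$. We have $S_p=T_p/I_p$, where
$I_p$ is generated by the ideal of $\Gamma'$. By induction each $I_p$ has a pair
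$f_p,g_p$. Replacing the $g_p$ by powers, we may assume that these are
$l_0$-pairs for one integer $l_0$ and that $g_p \in I_p^2$.

Lift $f_p,g_p$ to elements $a_p,b_p$ of the completed local ring
$\widehat{\OO}_p$ of $\PP^2_R$. They form a system of parameters of
$\widehat{\OO}_p/\m\widehat{\OO}_p = T_p/\m T_p$, because $S_p/\m S_p$ has finite
length. The union $W$ of the schemes $W(a_p,b_p)$ satisfies
\[
W \cap X = \coprod_{p \in \Sigma} {\rm Spec}\big(T_p/(f_p,g_p)\big),
\]
and this scheme has support $\Gamma'$. Apply Theorem~\ref{plane} with $A=R$ to
obtain $F$, $G$ and $l$. Put
\[
f = F(x_0,x_1,x_2), \qquad g = G(x_0,x_1,x_2).
\]
These elements lie in $\m$. The map $X \rightarrow {\rm Spec}(R)$ is an
isomorphism over the punctured spectrum, and there $f,g$ differ by units from
local equations of $V(F) \cap X$ and $V(G) \cap X$. By
Theorem~\ref{plane}$(${\it a}$)$ the support of $V(F,G) \cap X$ is $\Gamma'$.
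Hence $\sqrt{(f,g)}=I$.

Let $\p$ be a minimal prime of $I$. It corresponds to a minimal prime $\q$ of
some $I_p$. Write $T=(T_p)_{\q}$. The map $R_{\p} \rightarrow T$ is flat and
local, and $\p T = \q T$. By Theorem~\ref{plane}$(${\it b}$)$ we have
$(F,g_p)T=(f_p,g_p)T$. This ideal has colength $l_0$ and is not contained in
$\q^2T$, whereas $g_p \in \q^2T$. Thus $T/(F)$ is a discrete valuation ring in
which $g_p$ has value $l_0$, and so $G$ has value $ll_0$. It follows that
$f \not\in \p^2R_{\p}$ and $\lambda(R_{\p}/(f,g))=ll_0$. Therefore $f,g$ is an
$ll_0$-pair for $I$.

Now let $R$ be excellent. Then $I\widehat{R}$ is radical, so it has an $l$-pair
for some $l \geq 2$. By Lemma~\ref{perturb} we may take its first member $f$ in
$I$. The formation of $J = ((f)+I^l) : \m^{\infty}$ commutes with completion. By
$($\ref{sat}$)$ the module $J/(f)$ becomes cyclic after completion, so $J=(f,g)$
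for some $g \in R$. For every minimal prime $\p$ of $I$ one has
$f \not\in \p^2R_{\p}$, since the corresponding statement holds in
$\widehat{R}$. As $\sqrt{J}=I$ and $J_{\p} = (f)+\p^lR_{\p}$, the elements $f,g$
form an $l$-pair for $I$. \QED

\medskip

\begin{Remark}
{\rm
\begin{itemize}
\item[$(${\it a}$)$]
Theorem~\ref{local} applies to $k[[x,y,z]]$, to the ring of convergent power
series ${\mathbb C}\{x,y,z\}$, and to the local ring of a closed point on a
smooth threefold over $k$. Over an algebraically closed field it covers the
primes with arbitrarily many generators constructed in \cite{Moh} and \cite{GP}.

\item[$(${\it b}$)$]
When $R$ is complete, the proof gives equations whose leading forms are
relatively prime, since $V(\overline{F},\overline{G})$ is finite. So the
associated graded ring of $R/(f,g)$ is a complete intersection as well.
\end{itemize} }
\end{Remark}

\medskip

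\section{Applications to space curves}

Over algebraically closed fields, the results of this section remove the local
complete intersection hypothesis from the theorems of Ferrand and Szpiro on space
curves \cite{F, S}. We first show that the local equations of
Theorem~\ref{local} can be chosen compatibly along a whole curve.

\begin{Theorem}\label{global}
Let $X$ be a smooth quasi-projective $k$-scheme of pure dimension three, and let
$\Gamma \subset X$ be a curve. Then $\Gamma$ is the support of an effective
Cartier divisor on some hypersurface section of $X$. In particular, $\Gamma$ is
the support of a local complete intersection subscheme of $X$.
\end{Theorem}
\demo
Let $\II$ be the ideal sheaf of $\Gamma$, and let $\Sigma$ be the finite set of
singular points of $\Gamma$. By Theorem~\ref{local} there is an $l \geq 2$ such
that $\II_p$ has an $l$-pair $f_p,g_p$ for every $p \in \Sigma$. Choose $n$ as in
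Lemma~\ref{perturb} for all these pairs, and put
${\mathcal J}=\II_{\Sigma}^n\,\II$.

Apply Serre's theorems on a projective closure of $X$. For $m \gg 0$ we obtain a
finite-dimensional space $V$ of sections that generates ${\mathcal J}(m)$. We
also obtain a section $f_0$ of $\II(m)$ which, in a local trivialization, is
congruent to $f_p$ modulo $\m_p^n\II_p$ for each $p \in \Sigma$. By
Lemma~\ref{perturb}, every $f \in f_0+V$ is the first member of an $l$-pair at
each point of $\Sigma$.

Let $q$ be a closed point of $\Gamma \setminus \Sigma$. The space $V$ maps onto
the two-dimensional space $\II_q/\m_q\II_q$, so the $f \in f_0+V$ that lie in
$\m_q\II_q$ form an affine subspace of codimension two. Since $\Gamma$ has
dimension one, a general $f \in f_0+V$ avoids all these subspaces. For such an
$f$ we have $\II_q=(f,g_q)$ for some $g_q$, and $f,g_q^{\,l}$ is an $l$-pair.

Thus $f$ is the first member of an $l$-pair at every closed point of $\Gamma$.
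Let $Z$ be the scheme defined by $f$ and $\II^l$, with its embedded points
removed. By $($\ref{sat}$)$ the ideal of $Z$ at each closed point is generated by
a regular sequence $f,g$. Hence $Z$ is a Cartier divisor on $V(f)$ with support
$\Gamma$. \QED

\medskip

We use the following theorem, due to Ferrand and Szpiro for $n=3$ \cite{S} and to
Mohan Kumar in general \cite{MK}: if an ideal of $k[x_1, \ldots, x_n]$ is locally
generated by a regular sequence of length $n-1$, then it has the same radical as
an ideal generated by $n-1$ elements. The ideal is not assumed to be radical.

\begin{Corollary}\label{affine}
Let $k$ be an algebraically closed field. Every curve in $\AF^3_k$ is the
set-theoretic intersection of two surfaces. Equivalently, every unmixed ideal of
height two in $k[x,y,z]$ is a set-theoretic complete intersection.
\end{Corollary}
\demo
By Theorem~\ref{global} the curve is the support of a local complete
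intersection subscheme of $\AF^3_k$. Apply the theorem just quoted to the ideal
of this subscheme. \QED

\medskip

In higher codimension we obtain the following.

\begin{Corollary}\label{higher}
Let $n \geq 3$, and let $\Gamma \subset \AF^n_k$ be a curve whose local rings
have embedding dimension at most three. Then $\Gamma$ is the set-theoretic
intersection of $n-1$ hypersurfaces.
\end{Corollary}
\demo
Fix generators of the ideal of $\Gamma$. At each point of $\Gamma$ their
differentials span a space of dimension at least $n-3$. At a smooth point this
dimension is $n-1$, so there the $(n-3)$-tuples of $k$-linear combinations with
dependent differentials have codimension at least three. Hence $n-3$ general
linear combinations have independent differentials along all of $\Gamma$. In a
neighborhood of $\Gamma$ they define a smooth scheme $X$ of pure dimension three.
The subscheme of $X$ given by Theorem~\ref{global} is then a closed local
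complete intersection in $\AF^n_k$, and Mohan Kumar's theorem applies. \QED

\medskip

\begin{Corollary}\label{bundle}
Every curve in $\PP^3_k$ is the set of zeros of a section of a vector bundle of
rank two.
\end{Corollary}
\demo
Ferrand \cite{F} proved this for the support of any local complete intersection
subscheme of pure dimension one. By Theorem~\ref{global} every curve is such a
support. \QED

\medskip

\begin{Remark}
{\rm Three related questions are not settled here. The bundle in
Corollary~\ref{bundle} need not split, so nothing follows about whether connected
curves in $\PP^3$ are set-theoretic complete intersections. We do not know
whether the bound on the embedding dimension in Corollary~\ref{higher} can be
dropped in characteristic zero; the independent smoothing in Step~3 uses that we
are in the plane. Finally, over a field that is not algebraically closed,
Corollary~\ref{affine} provides two equations only after a finite field
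extension. }
\end{Remark}

\medskip

\end{document}
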